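\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title{The Poisson equation at the edge of the $L^p$ spectrum and the Hardy--Littlewood maximal function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\Delta u+\lambda u=-f$ on a complete manifold with positive spectrum, at the critical value of $\lambda$ where solvability in $L^p$ breaks down. For $1\le p<2$ we show, with no curvature assumption, that data in $L^{p,1}$ give a solution in weak $L^p$.

We use this to determine how large a spectral gap forces the Hardy--Littlewood maximal theorem on a manifold with $\mathrm{Ric}\ge-(n-1)$. If $\lambda_1>\frac4{25}(n-1)^2$, the centered maximal operator is bounded on $L^q$ for all $q\ge2$ and for some $q<2$. If $\lambda_1=\frac14(n-1)^2$, it is of weak type $(1,1)$, which extends Str\"omberg's theorem for hyperbolic space.

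The constant $\frac14$ is optimal in every dimension. The constant $\frac4{25}$ is optimal for $n=2,3$ and for all $n\equiv1\pmod5$.
\end{abstract}

\section{Introduction}

Let $M$ be a complete Riemannian manifold of dimension $n\ge2$, and let $\lambda_1(M)$ be the bottom of the $L^2$ spectrum of $-\Delta$. We assume throughout that $\lambda_1(M)\ge a^2$ for some $a>0$, and we put $\rho=\frac{n-1}2$.

The first part of the paper concerns the equation
\begin{equation}\label{eq-pois}
\Delta u+\lambda u=-f.
\end{equation}
The heat semigroup decays on $L^p$ at least at the exponential rate $4a^2(p-1)/p^2$, so (\ref{eq-pois}) is solvable in $L^p$ when $\lambda$ is smaller than this number. On hyperbolic space this number is the edge of the $L^p$ spectrum \cite{DST}. For symmetric spaces, weak type estimates at the edge go back to Lohou\'e and Rychener \cite{LR}, see also \cite{A}, and rest on precise knowledge of the kernel. We show that the spectral gap alone is enough.

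\begin{theorem}\label{thm-poisson}
Let $M$ be complete with $\lambda_1(M)\ge a^2>0$. Let $1\le p<2$ and
\[
\lambda=\frac{4(p-1)}{p^2}\,a^2 .
\]
For every $f\in L^{p,1}(M)$ the Green's potential $u=G_\lambda f$ solves (\ref{eq-pois}) in the sense of distributions, and
\[
\|u\|_{p,\infty}\le C(p)\,a^{-2}\,\|f\|_{p,1}.
\]
\end{theorem}

Our main application is to the centered Hardy--Littlewood maximal function
\[
\cM f(x)=\sup_{R>0}\frac1{V_x(R)}\int_{B_x(R)}|f|,
\]
where $V_x(R)$ is the volume of the ball $B_x(R)$. When the volume grows exponentially, the covering arguments of the classical theory are not available. Str\"omberg \cite{St} proved nevertheless that $\cM$ is of weak type $(1,1)$ on symmetric spaces of noncompact type, and Anker, Damek and Yacoub \cite{ADY} did the same for harmonic $AN$ groups. Without homogeneity the theorem can fail, see \cite{St, Li, MPSV}, and one would like to know which geometric conditions guarantee it. The positive results known to us need a special structure, such as rotational symmetry or explicit ends \cite{MPSV}, or Gromov hyperbolicity. For instance, Chalmoukis, Meda, Papageorgiou and Santagati \cite{CMPS} proved $L^q$ boundedness for $q>1/k$ on Cartan--Hadamard manifolds with curvature in $[-1,-k^2]$, $k>\frac12$.

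We assume only a lower bound on the Ricci curvature and a spectral gap. By Cheng's theorem \cite{C}, $\mathrm{Ric}\ge-(n-1)$ implies $\lambda_1(M)\le\rho^2$.

\begin{theorem}\label{thm-max}
Let $M$ be complete with $\mathrm{Ric}\ge-(n-1)$ and $\lambda_1(M)\ge a^2$, where $\frac45\rho<a\le\rho$. Define $p\in[1,2)$ by
\begin{equation}\label{eq-p}
\frac{p-1}{p^2}=\frac\rho a-1 .
\end{equation}
Then
\[
\|\cM f\|_{p,\infty}\le C(n,a)\,\|f\|_{p,1},
\]
and $\cM$ is bounded on $L^q(M)$ for every $q>p$, with norm at most $C(n,a,q)$. In particular, if $\lambda_1(M)=\frac14(n-1)^2$, then $\cM$ is of weak type $(1,1)$.
\end{theorem}

Nothing is assumed about the topology, the injectivity radius or the volume of unit balls. The weak type $(1,1)$ statement covers all conformally compact Einstein manifolds whose conformal infinity has nonnegative Yamabe invariant \cite{Le}. It also covers all hyperbolic manifolds with critical exponent $\delta\le\frac12(n-1)$, while the $L^2$ bound covers those with $\delta<\frac45(n-1)$, see \cite{Su2}.

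Both thresholds in Theorem \ref{thm-max} are genuine. Put $\delta_n=\frac45(n-1)$ for $n=2,3$, and let $\delta_n$ be the integer part of $\frac45(n-1)$ for $n\ge4$.

\begin{theorem}\label{thm-sharp}
\begin{enumerate}
\item[(i)] Let $\frac12\rho\le a<\rho$. There is a complete $n$-manifold with sectional curvature at least $-1$ and $\lambda_1\ge a^2$, on which $\cM$ is unbounded from $L^{q,1}$ to $L^{q,\infty}$ for every $1\le q<\rho/a$.
\item[(ii)] Let $0<a<\frac12\delta_n$. There are $c>0$, complete $n$-manifolds $M_j$ with sectional curvature at least $-1$ and $\lambda_1(M_j)\ge a^2$, and sets $A_j\subset M_j$ of finite positive volume, such that
\[
|\{\cM 1_{A_j}\ge c\}|\,/\,|A_j|\to\infty .
\]
For $n=2,3$ one can take a single manifold $M_j=M$, on which $\cM$ is then unbounded on $L^q$ for every finite $q$.
\end{enumerate}
\end{theorem}

By (i), no smaller gap than $\frac14(n-1)^2$ implies the weak type $(1,1)$ inequality. If $n=2,3$ or $n\equiv1\pmod5$, then $\frac12\delta_n=\frac45\rho$. In these dimensions there is a uniform $L^2$ estimate above the gap $\frac4{25}(n-1)^2$, and below it there is no uniform $L^q$ estimate for any finite $q$.

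Three points are left open. In the remaining dimensions we show only that $\frac4{25}$ is asymptotically optimal. We do not treat the case $a=\frac45\rho$. For $\frac45\rho<a<\rho$ we only locate the best exponent between $\rho/a$ and $p$, two numbers which agree to first order as $a\to\rho$.

Section \ref{sect-prel} collects the facts that we need. Theorem \ref{thm-poisson} is proved in section \ref{sect-poisson}, and Theorems \ref{thm-max} and \ref{thm-sharp} in section \ref{sect-appl}.

\section{Preliminaries}\label{sect-prel}

We write $|E|$ for the volume of a set $E$. The letters $c$ and $C$ denote positive constants which may change from line to line.

\bigskip
\textbf{Lorentz spaces}

For $1\le p<\infty$ let
\[
\|f\|_{p,1}=\int_0^\infty|\{|f|>s\}|^{1/p}\,ds,\qquad
\|f\|_{p,\infty}=\sup_{s>0}\,s\,|\{|f|>s\}|^{1/p}.
\]
Then $\|f\|_p\le\|f\|_{p,1}$, with equality for $p=1$. The decreasing rearrangement of $u$ is at most $\|u\|_{p,\infty}t^{-1/p}$, so $\int_E|u|^{p-1}\le p|E|^{1/p}\|u\|_{p,\infty}^{p-1}$. Taking $E=\{|f|>s\}$ and integrating in $s$ gives
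\begin{equation}\label{eq-holder}
\int_M|f|\,|u|^{p-1}\le p\,\|f\|_{p,1}\,\|u\|_{p,\infty}^{p-1}.
\end{equation}

\bigskip
\textbf{Spectrum and Green's function}

The assumption $\lambda_1(M)\ge a^2$ means that
\begin{equation}\label{eq-poincare}
a^2\int_M\phi^2\le\int_M|\nabla\phi|^2\qquad\text{for all }\phi\in W^{1,2}(M).
\end{equation}
In the examples we verify it by the usual criterion. If a vector field $Y$ satisfies $|Y|\le1$ and $\operatorname{div}Y\ge2a$ weakly on an open set, then (\ref{eq-poincare}) holds for $\phi$ compactly supported in that set, because $2a\int\phi^2\le2\int|\phi||\nabla\phi|$.

Let $H(x,y,t)$ be the heat kernel. For $0\le\lambda<a^2$ set
\[
G_\lambda(x,y)=\int_0^\infty e^{\lambda t}H(x,y,t)\,dt,\qquad
G_\lambda f(x)=\int_MG_\lambda(x,y)f(y)\,dy.
\]
This is the kernel of $(-\Delta-\lambda)^{-1}$ on $L^2(M)$. It is the increasing limit of the corresponding Dirichlet Green's functions along an exhaustion of $M$.

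If $\mathrm{Ric}\ge-(n-1)$, we have the following standard facts.
\begin{enumerate}
\item[(i)] The distance $r$ from any point satisfies $\Delta r\le2\rho\coth r$ weakly.
\item[(ii)] We have $V_x(R)\le C(n)e^{2\rho R}$, and $V_x(2R)\le C(n,D)V_x(R)$ for $R\le D$.
\item[(iii)] If $1\le t\le2$ and $d(x,y)\le D$, then $H(x,y,t)\ge c(n,D)/V_x(1)$, see \cite{LY, SC}.
\end{enumerate}

\bigskip
\textbf{Convex cocompact groups}

Let $\Gamma$ be a nonelementary torsion free convex cocompact group of isometries of $\mathbb H^n$, with critical exponent $\delta\in[\rho,2\rho)$. Thus $\Gamma$ acts cocompactly on the convex hull $K$ of its limit set, and $\Gamma\backslash\mathbb H^n$ has infinite volume. Fix $o\in K$. By results of Sullivan \cite{Su1, Su2},
\begin{equation}\label{eq-sullivan}
\lambda_1(\Gamma\backslash\mathbb H^n)=\delta(2\rho-\delta),\qquad
ce^{\delta t}\le\#\{\gamma\in\Gamma:d(z,\gamma o)\le t\}\le Ce^{\delta t},
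\end{equation}
uniformly for $z\in K$ and all large $t$.

Such a group with $\delta=\delta_n$ exists in every dimension. For $n=2,3$ the exponents of free convex cocompact groups fill the interval $(0,n-1)$, see \cite{B}. For $n\ge4$ we take a torsion free cocompact lattice of a totally geodesic $\mathbb H^{\delta_n+1}\subset\mathbb H^n$.

Let $r=d(\cdot,K)$ and let $\pi$ be the nearest point projection onto $K$. Convexity gives $\Delta r\ge2\rho\tanh r$ weakly outside $K$. If $t=d(\pi x,\pi y)$, hyperbolic trigonometry gives $\cosh d(x,y)\ge\cosh r(x)\cosh r(y)(\cosh t-1)$. Hence
\begin{equation}\label{eq-broken}
d(x,y)\ge r(x)+t+r(y)-C\qquad\text{if }t\ge1.
\end{equation}

\section{The Poisson equation}\label{sect-poisson}

In this section we prove Theorem \ref{thm-poisson}. If we multiply (\ref{eq-pois}) by $u^{p-1}$ and apply (\ref{eq-poincare}) to $u^{p/2}$, the two main terms cancel exactly. We therefore modify these powers below a level $s$, in such a way that the remainder controls the volume of $\{u>s\}$. For $p=1$ this is the familiar truncation argument. Applying the Poincar\'e inequality to a cut off along level sets is also how Munteanu and Sesum \cite{MS} estimate the integral of the Green's function between two levels.

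\begin{lemma}\label{lem-level}
Let $1<p<2$ and $\kappa=a^2/\lambda=\frac{p^2}{4(p-1)}>1$. Let $\Omega$ be a bounded smooth domain and $f\ge0$ a bounded function. If $u\in W_0^{1,2}(\Omega)$ is a nonnegative solution of (\ref{eq-pois}), then for every $s>0$
\[
(a^2-\lambda)\,s^p\,|\{u>s\}|\le\kappa\int_\Omega fu^{p-1}.
\]
\end{lemma}

\begin{proof}
After dividing $u$ and $f$ by $s$ we may assume that $s=1$. Define
\[
\eta(t)=\begin{cases}t,&0\le t\le1,\\ t^{p/2},&t\ge1,\end{cases}
\qquad
g(t)=\begin{cases}t,&0\le t\le1,\\ 1+\kappa(t^{p-1}-1),&t\ge1.\end{cases}
\]
Both functions are Lipschitz and vanish at $0$. One checks directly that
\[
g'=(\eta')^2,\qquad g(t)\le\kappa t^{p-1},\qquad
\kappa\eta(t)^2-tg(t)=(\kappa-1)\min(t^2,t).
\]
We test (\ref{eq-pois}) with $g(u)$ and apply (\ref{eq-poincare}) to $\eta(u)$. This gives
\begin{align*}
\kappa\int_\Omega fu^{p-1}\ge\int_\Omega fg(u)
&=\int_\Omega|\nabla\eta(u)|^2-\lambda\int_\Omega ug(u)\\
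&\ge\lambda\int_\Omega\big(\kappa\eta(u)^2-ug(u)\big)\\
&=(a^2-\lambda)\int_\Omega\min(u^2,u).
\end{align*}
The last integral is at least $|\{u>1\}|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-poisson}]
By linearity, and since $|G_\lambda f|\le G_\lambda|f|$, we may assume $f\ge0$. Let $\Omega_i$ be an exhaustion of $M$ by bounded smooth domains. Since $\lambda<a^2\le\lambda_1(\Omega_i)$, the problem
\[
\Delta u_i+\lambda u_i=-\min(f,i)\ \text{ in }\Omega_i,\qquad u_i=0\ \text{ on }\partial\Omega_i
\]
has a bounded nonnegative solution, and $u_i$ increases to $u=G_\lambda f$.

Let $p>1$. Lemma \ref{lem-level} and (\ref{eq-holder}) give
\[
(a^2-\lambda)\|u_i\|_{p,\infty}^p\le p\kappa\,\|f\|_{p,1}\|u_i\|_{p,\infty}^{p-1}.
\]
The quantity $\|u_i\|_{p,\infty}$ is finite and $a^2-\lambda=a^2(2-p)^2/p^2$. Hence
\[
\|u_i\|_{p,\infty}\le\frac{p^3\kappa}{(2-p)^2a^2}\,\|f\|_{p,1}.
\]
If $p=1$, then $\lambda=0$. Testing with $\min(u_i,s)$ we get
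\[
a^2s^2\,|\{u_i>s\}|\le\int_{\Omega_i}|\nabla\min(u_i,s)|^2\le s\,\|f\|_1.
\]
In both cases the estimate passes to the increasing limit $u$.

Finally, $u$ is locally integrable. For $p>1$ this follows from the estimate. For $p=1$ and a compact set $E$ we have $\int_Eu\le\|f\|_1\sup G_01_E$, which is finite by the maximum principle. Therefore $u_i\to u$ in $L^1_{loc}$ and $u$ solves (\ref{eq-pois}).
\end{proof}

Theorem \ref{thm-poisson} is sharp. Consider $\mathbb R\times T^{n-1}$ with the metric $dr^2+e^{2r}|d\xi|^2$, for which we may take $a=\rho$. Let $f=e^{-2\rho r/p}F(r)$, where $F\ge0$ has compact support. Conjugation by $e^{-2\rho r/p}$ turns $\Delta+\lambda$ into $\partial_r^2-m\partial_r$, with $m=2\rho(2/p-1)>0$. Therefore, to the right of the support of $F$,
\[
G_\lambda f=\frac1m\Big(\int F\,dr\Big)e^{-2\rho r/p}.
\]
This function is not in $L^p$. It is not in $L^{q,\infty}$ for $q<p$ either, so the value of $\lambda$ allowed for a given exponent cannot be increased. Taking $F=1_{[0,N]}$ with $N\to\infty$ shows that $L^{p,1}$ cannot be replaced by $L^p$ when $p>1$.

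\section{Applications to the maximal function}\label{sect-appl}

As in \cite{St}, we dominate the averages over large balls by a single integral operator. In our setting this operator is $G_\lambda$. The proof of Theorem \ref{thm-max} has three steps.
\begin{enumerate}
\item[(i)] The spectral gap forces balls to grow at least like $e^{2aR}$.
\item[(ii)] The Ricci bound prevents $G_\lambda$ from decaying faster than $e^{-2ar}$, provided that $\lambda=4a(\rho-a)$.
\item[(iii)] Theorem \ref{thm-poisson} applies to this $\lambda$ as soon as $\lambda<a^2$, that is, as soon as $a>\frac45\rho$.
\end{enumerate}

In the next two lemmas $M$ is as in Theorem \ref{thm-max}, and the constants depend only on $n$. The first is a uniform version of a volume estimate of Li and Wang \cite{LW}.

\begin{lemma}\label{lem-vol}
For all $x\in M$ and $R\ge1$ we have $V_x(R)\ge c\,V_x(1)\,e^{2aR}$.
\end{lemma}

\begin{proof}
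We may assume $R\ge2$. Let $r=d(x,\cdot)$ and apply (\ref{eq-poincare}) to
\[
\phi=e^{-a\max(r,1)}\min\big(1,(R-r)_+\big).
\]
We have $\nabla\phi=0$ on $B_x(1)$ and $|\nabla\phi|=a\phi$ on $B_x(R-1)\setminus B_x(1)$. On the rest of $B_x(R)$ we have $|\nabla\phi|\le(a+1)e^{-a(R-1)}$. The integrals over the middle region cancel, and we are left with
\[
a^2e^{-2a}V_x(1)\le(a+1)^2e^{-2a(R-1)}V_x(R).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem-green}
Let $\lambda=4a(\rho-a)$. For all $x,y\in M$,
\[
G_\lambda(x,y)\ge\frac c{V_x(1)}\,e^{-2a\,d(x,y)}.
\]
\end{lemma}

\begin{proof}
Fix $x$, let $r=d(x,\cdot)$, and put $b(r)=e^{-2ar}+e^{-(2a+1)r}$. By the choice of $\lambda$, and since $2a>\rho$,
\[
b''+2\rho b'+\lambda b=(4a+1-2\rho)e^{-(2a+1)r}\ge e^{-(2a+1)r}.
\]
For $r\ge1$ we also have $2\rho(\coth r-1)|b'|\le Ce^{-(2a+2)r}$. Since $b'<0$, the Laplacian comparison theorem gives $r_0=r_0(n)\ge1$ such that
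\[
(\Delta+\lambda)\,b(r)\ge0\qquad\text{weakly on }\{r>r_0\}.
\]
Moreover $b(r)\in W^{1,2}(M)$, because $V_x(R)\le Ce^{2\rho R}$ and $2a>\rho$.

Let $v=G_\lambda1_{B_x(1)}$. Since $\lambda<a^2$, this function lies in $W^{1,2}(M)$, and $(\Delta+\lambda)v=0$ on $\{r>1\}$. By the heat kernel bound and local doubling, for $y\in B_x(r_0+1)$ we have
\[
v(y)\ge\int_1^2\int_{B_x(1)}H(y,z,t)\,dz\,dt\ge c\,\frac{V_x(1)}{V_y(1)}\ge2c_0,
\]
where $c_0=c_0(n)>0$. As $b\le2$, the function $w=(c_0b(r)-v)_+\in W^{1,2}(M)$ vanishes on $B_x(r_0+1)$. By completeness it is an admissible test function for the inequality $(\Delta+\lambda)(c_0b(r)-v)\ge0$ on $\{r>r_0\}$. We obtain
\[
a^2\int_Mw^2\le\int_M|\nabla w|^2\le\lambda\int_Mw^2 .
\]
Hence $w=0$, that is, $v\ge c_0b(r)$ on $M$. Finally, by the semigroup property,
\[
G_\lambda(x,y)\ge\int_MH(x,z,1)\,G_\lambda(z,y)\,dz\ge\frac c{V_x(1)}\,v(y).
\]
This proves the lemma.
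\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-max}]
Let $\lambda=4a(\rho-a)$. By (\ref{eq-p}) we have $\lambda=4a^2(p-1)/p^2$. If $R\ge1$ and $y\in B_x(R)$, then Lemmas \ref{lem-vol} and \ref{lem-green} give
\[
\frac1{V_x(R)}\le\frac{Ce^{-2aR}}{V_x(1)}\le C\,G_\lambda(x,y).
\]
Therefore
\[
\cM f\le\cM_0f+C\,G_\lambda|f|,
\]
where $\cM_0$ is the maximal operator over radii $R\le1$. By local doubling and the Vitali covering lemma, $\cM_0$ is of weak type $(1,1)$. It is therefore of weak type $(p,p)$, and in particular it maps $L^{p,1}$ to $L^{p,\infty}$. The second term is estimated by Theorem \ref{thm-poisson}. The $L^q$ bounds follow by Marcinkiewicz interpolation with the trivial $L^\infty$ bound.
\end{proof}

\subsection{Sharpness of the two thresholds}

The first example is modelled on Str\"omberg's counterexample in \cite{St}, see also \cite{MPSV}.

\begin{proof}[Proof of Theorem \ref{thm-sharp} (i)]
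Let $k=a/\rho\in[\frac12,1)$. Choose a smooth nonincreasing function $\beta$ with $\beta=1$ on $(-\infty,0]$ and $\beta=k$ on $[1,\infty)$, and let $\sigma(r)=\exp\int_0^r\beta$. Then $\sigma(r)\le Ce^{kr}$ for all $r$. Give $\mathbb R\times\mathbb R^{n-1}$ the metric
\[
dr^2+\sigma(r)^2|d\xi|^2 .
\]
Its sectional curvatures lie between $-\beta^2$ and $-\beta^2-\beta'$, so they are at least $-1$. Since $\Delta r=2\rho\beta\ge2a$, we have $\lambda_1\ge a^2$.

Let $R\ge2$ and $x=(r_1,\xi_1)$ with $-1\le r_1\le0$. Consider a path of length at most $R$ from $x$ to $(r,\xi)$, and let $-s\le0$ be its lowest height. Then $|r|\le R+1$, $2s+r\le R+1$ and $|\xi-\xi_1|\le Re^s$. As $k\ge\frac12$, it follows that
\[
V_x(R)\le C\int_{-R-1}^{R+1}\big(Re^{(R-r)/2+kr}\big)^{n-1}dr\le CR^ne^{2aR}.
\]
Let $A$ be the unit ball centered at $(-R,0)$. Its volume does not depend on $R$. If $|\xi_1|\le e^R$, then $A\subset B_x(R+2)$, and hence $\cM1_A(x)\ge cR^{-n}e^{-2aR}$. These points $x$ form a set of volume at least $ce^{2\rho R}$. Thus
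\[
\|\cM1_A\|_{q,\infty}\ge cR^{-n}e^{2(\rho/q-a)R},
\]
which tends to infinity with $R$ if $q<\rho/a$.
\end{proof}

For the second example we slow down the growth of the ends of a convex cocompact manifold, until the core occupies a definite proportion of every large ball in the universal cover.

\begin{proof}[Proof of Theorem \ref{thm-sharp} (ii)]
Let $\Gamma$, $K$, $o$, $r$ and $\pi$ be as in section \ref{sect-prel}, with $\delta=\delta_n$. Since $\delta\le\frac85\rho$, we have $\delta(2\rho-\delta)\ge\delta^2/4$. Fix $k<1$ such that
\[
a<k\rho<\delta/2 .
\]
Let $L$ be large. By mollifying a Lipschitz function of $r$ with a radial kernel we obtain a smooth $\Gamma$-invariant function $\varphi$, with $1\le e^\varphi\le1/k$, such that
\[
e^\varphi=1\ \text{ on }\{r\le2L\},\qquad e^\varphi=1/k\ \text{ on }\{r\ge3L\},\qquad|\nabla\varphi|+|\nabla^2\varphi|\le C/L .
\]
Let $\tilde g=e^{2\varphi}g$, where $g$ is the hyperbolic metric, and let $X=(\Gamma\backslash\mathbb H^n,\tilde g)$.

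\begin{claim}\label{claim-class}
If $L$ is large, then after multiplying $\tilde g$ by a constant, every covering of $X$ has sectional curvature at least $-1$ and $\lambda_1\ge a^2$.
\end{claim}

\begin{proof}
The sectional curvatures of $\tilde g$ are $e^{-2\varphi}(-1+O(1/L))\ge-1-C/L$. The vector field $Y=e^{-\varphi}\nabla r$ has unit length for $\tilde g$. On $\{r>L\}$ it satisfies
\[
\operatorname{div}_{\tilde g}Y=e^{-\varphi}\big(\Delta r+(n-1)\langle\nabla\varphi,\nabla r\rangle\big)\ge2k\rho-C/L .
\]
So functions on $X$ supported in $\{r\ge L\}$ have Rayleigh quotient at least $k^2\rho^2-C/L$. By (\ref{eq-sullivan}), functions supported in $\{r\le2L\}$ have Rayleigh quotient at least $\delta^2/4>k^2\rho^2$.

Choose functions $\chi_1,\chi_2$ of $r$, supported in these two sets, with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_i|\le C/L$. The identity
\[
|\nabla\phi|^2=\sum_i|\nabla(\chi_i\phi)|^2-\phi^2\sum_i|\nabla\chi_i|^2
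\]
gives $\lambda_1(X)\ge k^2\rho^2-C/L$. Since $k\rho>a$, a rescaling by $1+O(1/L)$ gives both bounds for $X$. Passing to a covering does not decrease $\lambda_1$, because positive eigenfunctions lift.
\end{proof}

Fix such an $L$. From now on constants may depend on $\Gamma$, $k$ and $L$. The maximal function is unchanged by rescaling, so we continue to work with $\tilde g$. Denote its distance and its balls in $\mathbb H^n$ by $\tilde d$ and $\tilde B$. Volumes for $g$ and $\tilde g$ are comparable. Let $A=\{r\le1\}$.

\begin{claim}\label{claim-density}
There is $c>0$ with the following property. For every $s>0$ there is $T>0$ such that, whenever $r(x)\le s$, the ball $B=\tilde B_x(T+r(x)/k)$ satisfies $|A\cap B|\ge c|B|$.
\end{claim}

\begin{proof}
We have $\tilde d(x,\pi x)\le r(x)/k$, the set $K$ is convex, and $\tilde g=g$ on $A$. Hence $A\cap B$ contains the unit ball about each orbit point $\gamma o$ with $d(\pi x,\gamma o)\le T-1$. These balls have bounded overlap, so (\ref{eq-sullivan}) gives
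\[
|A\cap B|\ge ce^{\delta T}
\]
for large $T$. It remains to show that $|B|\le Ce^{\delta T}$, with $C$ independent of $s$.

Let $t(y)=d(\pi x,\pi y)$. By cocompactness and (\ref{eq-sullivan}), the set $\{t\le j,\ r\le h\}$ is covered by $Ce^{\delta j}$ hyperbolic balls of radius $h+C$. Therefore
\begin{equation}\label{eq-count}
|\{t\le j,\ r\le h\}|\le Ce^{\delta j+2\rho h}\qquad\text{for }j,h\ge0 .
\end{equation}

Let $y\in B$ and suppose first that $t(y)\ge1$. Any path from $x$ to $y$ has hyperbolic length at least $r(x)+r(y)-C$ inside $\{r\ge3L\}$. If the path leaves this set, the reason is that $r$ is $1$-Lipschitz. Otherwise it follows from (\ref{eq-broken}). Lengths in this set are multiplied by $1/k$ and no length is decreased, so using (\ref{eq-broken}) again we get
\[
\tilde d(x,y)\ge\frac{r(x)}k+t(y)+\frac{r(y)}k-C .
\]
Thus $r(y)\le k(T-t(y)+C)$. By (\ref{eq-count}) and $2k\rho<\delta$, these points $y$ fill a volume at most
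\[
C\sum_{1\le j\le T+C}e^{\delta j+2k\rho(T-j)}\le Ce^{\delta T}.
\]

Suppose now that $t(y)<1$. From $\tilde d(x,y)\ge(r(y)-r(x)-3L)/k$ we get $r(y)\le kT+2s+3L$. By (\ref{eq-count}) these points fill a volume at most $Ce^{2k\rho T+4\rho s}$. This is less than $e^{\delta T}$ when $T$ is large in terms of $s$, and the claim follows.
\end{proof}

A finitely generated linear group is residually finite. So there are nested proper normal subgroups $\Gamma_j\subset\Gamma$ of finite index with trivial intersection. Let $M_j=(\Gamma_j\backslash\mathbb H^n,\tilde g)$ and $A_j=\Gamma_j\backslash A$. Fix $s$. Since $\Gamma$ acts cocompactly on $\{r\le s\}$, all the balls in Claim \ref{claim-density} embed in $M_j$ when $j$ is large. Then $\cM1_{A_j}\ge c$ on $\Gamma_j\backslash\{r\le s\}$, and
\begin{equation}\label{eq-ratio}
\liminf_{j\to\infty}\frac{|\{\cM1_{A_j}\ge c\}|}{|A_j|}\ge\frac{|\Gamma\backslash\{r\le s\}|}{|\Gamma\backslash A|}.
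\end{equation}
The right side tends to infinity with $s$, because $X$ has infinite volume. Together with Claim \ref{claim-class} this proves the first assertion.

For $n=2,3$ the group $\Gamma$ is free, and we can join these coverings into one. Let $\gamma_1$ be an element of a free basis, and choose distinct points $\alpha_j,\omega_j$ in $Q_j=\Gamma_j\backslash\Gamma$. Change the action of $\gamma_1$ on $\bigsqcup_jQ_j$ by exchanging the images of $\omega_j$ and $\alpha_{j+1}$ for every $j$. Each exchange joins $Q_{j+1}$ to the preceding pieces, and deleting one edge from a finite Schreier graph does not disconnect it. Hence the new action is transitive, and it defines a connected covering $M$ of $X$.

The manifold $M$ is tiled by copies of a Dirichlet domain of $\Gamma$, indexed by $\bigsqcup_jQ_j$. Let $A_j$ now be the part of $\{r\le1\}$ lying in the tiles indexed by $Q_j$. For fixed $s$, the balls of Claim \ref{claim-density} centered in one tile of $\mathbb H^n$ meet only finitely many tiles. So for large $j$, and for all but a bounded number of the tiles of $Q_j$, the balls centered in the tile are embedded in $M$ and stay within the tiles of $Q_j$. Since $\#Q_j\to\infty$, (\ref{eq-ratio}) holds again. This completes the proof.
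\end{proof}

\end{document}
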